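\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[final=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem~A}
\newtheorem*{corB}{Corollary~B}
\newtheorem*{thmC}{Theorem~C}
\newtheorem*{thmD}{Theorem~D}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\newtheorem{question}[thm]{Question}

\DeclareMathOperator{\core}{core}
\DeclareMathOperator{\GL}{GL}
\newcommand{\W}{\mathcal W}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathbb F}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\simp}{\partial_{\triangle}}

\begin{document}
\title[Nagata and Lipschitz dimensions]{The Nagata and Lipschitz dimensions of a CAT(0) cube complex}
\author{Claude}
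\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
To each vertex of a $D$-dimensional CAT(0) cube complex $X$ we attach a partition with at most $D$ parts, called its \emph{shape}, by splitting the linear span of the hyperplanes that separate it from a base vertex into Jordan blocks. This resembles the decomposition underlying Hagen's simplicial boundary. We prove that the shape map is Lipschitz light. It follows that the Assouad--Nagata dimension and the Lipschitz dimension of $X$ are both equal to $D$, which strengthens Wright's theorem on asymptotic dimension. The same upper bounds hold for all median metric spaces of rank $D$. We also show that the 1-skeleton of $X$ embeds isometrically in an affine building for $\GL_{2D}$, and that the visible simplices of the simplicial boundary embed in the spherical building at infinity.
\end{abstract}

\small
\tableofcontents
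\normalsize

\section*{Introduction}
Much of what is known about the metric geometry of CAT(0) cube complexes comes from comparing them with trees. If the hyperplanes of $X$ can be divided into $N$ families, each consisting of pairwise non-crossing hyperplanes, then $X$ embeds isometrically in a product of $N$ trees. This happens for the complexes associated with Coxeter groups~\cite{DJ}, for universal covers of compact special complexes, and for 2-dimensional complexes of bounded degree~\cite{CH}. It does not happen in general. Answering a question of Chepoi, Haglund, Niblo and Sageev, Chepoi and Hagen found a 5-dimensional complex of bounded degree that embeds isometrically in no finite product of trees~\cite{CH}.

Nevertheless, Wright proved that a $D$-dimensional CAT(0) cube complex has asymptotic dimension at most $D$~\cite{Wright}; see~\cite{Oyakawa} for a Borel version. Thus, for each $s$, the complex is covered by $D+1$ families of uniformly bounded, $s$-separated sets. For applications to Lipschitz extension, embeddings, random walks and filling inequalities, one needs the sets to have diameter at most a constant multiple of $s$. This is the requirement of finite \emph{(Assouad--)Nagata dimension}~\cite{LS}. A stronger requirement is finite \emph{Lipschitz dimension}, in the sense of Cheeger and Kleiner~\cite{CK}, which asks that the covers at all scales be pulled back along a single Lipschitz map to a Euclidean space. It is strictly stronger: the Heisenberg group has finite Nagata dimension and infinite Lipschitz dimension~\cite{David}.

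A subspace of a product of $N$ trees has both dimensions at most $N$~\cite{LS,David}, but $N$ cannot be bounded in terms of $D$. Wright's covers come from iterating a map that contracts some distances much more than others, and the diameter bound that one reads off from the iteration is superlinear in $s$. Finite-dimensional cube complexes are mentioned in~\cite{LSU} as examples of spaces with linear control, but we know of no proof of this in the literature, and of no finiteness result for their Lipschitz dimension. This paper answers the following question: \emph{Are the Nagata dimension and the Lipschitz dimension of a CAT(0) cube complex bounded by its dimension?}

Our construction has a parallel in the idea behind the \emph{simplicial boundary} $\simp X$. Hagen showed that, up to finitely many hyperplanes, the set of hyperplanes crossing a geodesic ray splits into at most $D$ minimal pieces, and that these pieces do not change when the set is altered by a finite amount~\cite[Theorem~3.10]{Hagen}. The pieces become the vertices of a simplex at infinity. To cover $X$ at a given scale, we use a decomposition for geodesic \emph{segments}, with bounded errors in place of finite ones. Dilworth's theorem does split the hyperplanes crossing a segment into $D$ chains, but the splitting is far from unique. We recover uniqueness by decomposing the linear span of the hyperplanes rather than the set itself.

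We now describe the results. None of them assumes local finiteness or a group action unless this is stated.

\vspace{2mm}
\textbf{The shape of a vertex.} Fix a base vertex $o$. Let $V$ be the vector space whose basis is the set of hyperplanes, and let the operator $t$ send each hyperplane to a generic linear combination of the hyperplanes separating it from $o$. The hyperplanes separating $o$ from a vertex $x$ span a subspace $V_x$ on which $t$ is nilpotent, with at most $D$ Jordan blocks. These blocks resemble Hagen's minimal pieces. Their sizes form the \emph{shape} $\lambda(x)\in\ZZ^D$.

The counterpart of Hagen's uniqueness statement is Proposition~\ref{prop:labels}. Along any path on which the shape varies by a bounded amount, the spaces $V_x$ all contain one common subspace of bounded codimension, and so the path has bounded diameter. The bounds are linear, and this yields:

\begin{thmA}[Theorem~\ref{thm:median}, Theorem~\ref{thm:dimension}]
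Let $M$ be a median metric space of rank at most $D$, where $1\leq D<\infty$. Then there is a $4D^2$-light map $M\to\RR^D$. For every $s>0$, the space $M$ is covered by $D+1$ families of $s$-separated sets of diameter at most $8D^3s$. In particular, a $D$-dimensional CAT(0) cube complex, with either the $\ell^1$ metric or the CAT(0) metric, has Nagata dimension and Lipschitz dimension equal to $D$.
\end{thmA}

Light maps are defined in Section~\ref{sec:dimprelim}. The proof does not use Wright's theorem, and so gives a short new proof of it.

\vspace{2mm}
\textbf{Metric consequences.} Known results about Nagata dimension now apply to all finite-dimensional cube complexes.

\begin{corB}[Corollaries~\ref{cor:groups}--\ref{cor:separation}]
Let $X$ be a $D$-dimensional CAT(0) cube complex.
\begin{enumerate}
\item Every group acting properly and cocompactly on $X$ has Nagata dimension at most $D$.
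\item For all small $p>0$, the snowflake $(X,d^p)$ admits a bi-Lipschitz embedding in a product of $D+1$ trees.
\item Lipschitz maps from subsets of $X$ to a Banach space, or to a complete CAT(0) space, extend to $X$ with a bounded loss in the Lipschitz constant.
\item $X$ has Markov type 2.
\item If $X$ has bounded degree, then its separation profile is $O(N/\log N)$.
\end{enumerate}
\end{corB}

\textbf{Buildings.} The space $V$ is a module over a ring of power series, and the submodules $V_x$ can be turned into lattices. Consequently, the embedding problem of~\cite{CH} has a positive solution once products of trees are replaced by affine buildings.

\begin{thmC}[Theorem~\ref{thm:building}]
Let $X$ be a $D$-dimensional CAT(0) cube complex. There is a field $\Bbbk$ such that the 1-skeleton of $X$ embeds isometrically in the Bruhat--Tits building of $\GL_{2D}(\Bbbk((t)))$, equipped with its $\ell^1$ metric.
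\end{thmC}

\textbf{The simplicial boundary.} Following a ray to infinity brings us to Hagen's construction. The Jordan blocks that grow without bound determine a subspace of $\Bbbk((t))^{2D}$, and this subspace records exactly the simplex that the ray represents.

\begin{thmD}[Theorem~\ref{thm:boundary}]
The poset of visible simplices of $\simp X$ embeds in the poset of proper nonzero subspaces of $\Bbbk((t))^{2D}$. If $X$ is fully visible, then the barycentric subdivision of $\simp X$ is a full subcomplex of a spherical building of type $A_{2D-1}$.
\end{thmD}

\textbf{Sources of the method.} Hagen's theorem parallels our construction, although it is not a formal ingredient in the proof of Theorem~A. The partition $\lambda(x)$ is the invariant that Greene and Kleitman attach to a finite poset~\cite{Greene,GK}. Its description by generic nilpotent matrices is due to Gansner and Saks~\cite{Gansner,Saks}, and Lemmas~\ref{lem:blocks} and~\ref{lem:box} are variants of facts from that theory; see the survey~\cite{BF}. The subspaces used in Section~\ref{sec:cores} are instances of Kaplansky's fully invariant submodules~\cite{Kaplansky}. Bounding the dimension of a Euclidean building by folding it onto a flat goes back to Lang and Schlichenmaier~\cite{LS}. We prove the facts about posets and modules that we need, apart from Dilworth's theorem, the Jordan normal form and, in the last section, Matlis duality.

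\section{Preliminaries}\label{sec:prelim}
Background on cube complexes and median spaces can be found in~\cite{Bowditch,Chepoi,Sageev,vdV}.

\subsection{The poset of hyperplanes}
Throughout, $X$ is a CAT(0) cube complex of dimension at most $D$, where $1\leq D<\infty$. We write $X^0$ for its vertex set, $d$ for the graph metric on $X^0$, and $\W$ for the set of hyperplanes. We use the following standard facts. Each hyperplane partitions $X^0$ into two nonempty halfspaces, and distinct hyperplanes give distinct partitions. The distance between two vertices is the number of hyperplanes separating them. Two hyperplanes cross if and only if all four intersections of their halfspaces are nonempty. A family of pairwise-crossing hyperplanes has at most $D$ members.

Fix a base vertex $o$. For $H\in\W$, let $H^+$ be the halfspace of $H$ that does not contain $o$. Partially order $\W$ by writing $K\prec H$ when $H^+\subsetneq K^+$. For $x\in X^0$, let
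\[\W(x)=\{H\in\W\mid x\in H^+\}\]
be the set of hyperplanes separating $o$ from $x$. Then
\begin{equation}\label{eq:distance}
d(x,y)=|\W(x)-\W(y)|+|\W(y)-\W(x)|.
\end{equation}

\begin{defn}[Down-set, width]
A set $I\subseteq\W$ is a \emph{down-set} if $K\in I$ whenever $K\prec H$ and $H\in I$. The \emph{width} of $I$ is the supremum of the cardinalities of its antichains.
\end{defn}

\begin{lem}\label{lem:width}
For each vertex $x$, the set $\W(x)$ is a finite down-set of width at most $D$. Each hyperplane has finitely many predecessors.
\end{lem}

\begin{proof}
The set $\W(x)$ has $d(o,x)$ elements, and it is a down-set by the definition of $\prec$. Since every hyperplane belongs to some $\W(x)$, the last assertion follows. Let $H,K\in\W(x)$ be incomparable. Then $x$ lies in both $H^+$ and $K^+$, and $o$ lies in neither, while $H^+-K^+$ and $K^+-H^+$ are nonempty by incomparability. Hence $H$ and $K$ cross. An antichain in $\W(x)$ therefore has at most $D$ elements.
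\end{proof}

Dilworth's theorem~\cite{Dilworth} states that a finite poset of width at most $w$ is the disjoint union of $w$ chains, some of which may be empty.

\subsection{Median metric spaces}\label{sec:medianprelim}
A metric space is \emph{median} if, for any three points, exactly one point lies metrically between each two of them. Its \emph{rank} is the supremum of those $n$ for which it contains a median subalgebra isomorphic to $\{0,1\}^n$. The whole complex $X$, with the length metric obtained from the $\ell^1$ metric on each cube, is a median metric space of rank $\dim X$. This metric is bi-Lipschitz equivalent to the CAT(0) metric.

We need one standard structural fact~\cite{Bowditch,vdV}. In a median metric space of rank at most $D$, every finite set is contained in a finite median subalgebra $A$. Each such $A$ is the vertex set of a finite CAT(0) cube complex of dimension at most $D$. The hyperplanes of this complex carry positive weights $w(H)$ such that, for $x,y\in A$, the distance $d(x,y)$ is the total weight of the hyperplanes separating $x$ from $y$.

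\subsection{Nagata dimension and Lipschitz dimension}\label{sec:dimprelim}
Let $(M,d)$ be a metric space. A family of subsets of $M$ is \emph{$s$-separated} if points in distinct members are at distance greater than $s$. An \emph{$r$-chain} is a finite sequence $x_0,\ldots,x_m$ with $d(x_{j-1},x_j)\leq r$ for all $j$. We give $\RR^n$ the $\ell^\infty$ norm unless we say otherwise.

\begin{defn}[Nagata dimension]
The \emph{Nagata dimension} of $M$ is the least $n$ for which there is a constant $c$ with the following property: for each $s>0$, the space $M$ is covered by $n+1$ families, each $s$-separated, of sets of diameter at most $cs$.
\end{defn}

\begin{defn}[Light map, Lipschitz dimension]
A map $f:M\to\RR^n$ is \emph{$C$-light} if it is 1-Lipschitz and, for each $r>0$, every $r$-chain $x_0,\ldots,x_m$ whose image has diameter at most $r$ satisfies $d(x_0,x_m)\leq Cr$. The \emph{Lipschitz dimension} of $M$ is the least $n$ such that, for some $C$, there is a $C$-light map $M\to\RR^n$.
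\end{defn}

Up to rescaling $f$, these are the Lipschitz light maps of~\cite{CK}. Both dimensions are bi-Lipschitz invariants, and the Nagata dimension is at least the topological dimension~\cite{LS}.

\subsection{Nilpotent operators}
Let $t$ be a nilpotent operator on a finite-dimensional vector space $U$. Then $U$ is a direct sum of \emph{Jordan blocks}. A block of size $p$ has a basis $v,tv,\ldots,t^{p-1}v$, with $t^pv=0$. Checking one block at a time shows that, for $p\geq1$,
\begin{equation}\label{eq:count}
\#\{\text{blocks of size at least }p\}=\dim\left(t^{p-1}U\cap\ker t\right).
\end{equation}

\section{The shape of a vertex}\label{sec:shape}

\subsection{The module of hyperplanes}
Introduce independent indeterminates $c_{K,H}$, one for each pair $K\prec H$, and $a_{j,H}$, one for each $H\in\W$ and each $j\in\{1,\ldots,2D\}$. Let $\Bbbk$ be the field of rational functions in these indeterminates over $\mathbb Q$.

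\begin{defn}[Module of hyperplanes]
Let $V$ be the $\Bbbk$-vector space with basis $\W$. Define linear maps $t:V\to V$ and $\phi_j:V\to\Bbbk$ by
\[tH=\sum_{K\prec H}c_{K,H}\,K,\qquad\phi_j(H)=a_{j,H}.\]
For a down-set $I$, let $V_I$ be the span of $I$. We abbreviate $V_{\W(x)}$ to $V_x$.
\end{defn}

The sum is finite by Lemma~\ref{lem:width}. Each $V_I$ is $t$-invariant, and $t$ is nilpotent on $V_I$ when $I$ is finite. Every vector of $V_I$ lies in $V_J$ for some finite down-set $J\subseteq I$. Since these subspaces are spanned by subsets of one basis,
\[V_I\cap V_J=V_{I\cap J}\qquad\text{and}\qquad V_I+V_J=V_{I\cup J}\]
for all down-sets $I,J$.

\begin{lem}[Few blocks]\label{lem:blocks}
Let $I$ be a down-set of width at most $w$, where $w\leq2D$. If $v\in V_I$ satisfies $tv=0$ and $\phi_1(v)=\ldots=\phi_w(v)=0$, then $v=0$. In particular, $\dim(V_I\cap\ker t)\leq w$.
\end{lem}

\begin{proof}
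We may assume that $I$ is finite. Consider the linear map $V_I\to V_I\oplus\Bbbk^w$ given by $v\mapsto(tv,\phi_1(v),\ldots,\phi_w(v))$. Its matrix has columns indexed by $I$ and rows indexed by $I\sqcup\{1,\ldots,w\}$, and each entry is an indeterminate or zero. We must show that some $|I|\times|I|$ minor is a nonzero polynomial.

By Dilworth's theorem, $I$ is a disjoint union of chains $C_1,\ldots,C_w$. Substitute $c_{K,H}=1$ if $K$ immediately precedes $H$ in one of these chains, and $a_{j,H}=1$ if $H$ is the least element of $C_j$. Substitute 0 for all other indeterminates. Each column now has exactly one nonzero entry, equal to 1, and no two of these entries lie in the same row. Some $|I|\times|I|$ minor thus takes the value $\pm1$, and is therefore a nonzero polynomial.
\end{proof}

\subsection{Shapes and labels}
By Lemmas~\ref{lem:width} and~\ref{lem:blocks}, together with~\eqref{eq:count}, the operator $t$ has at most $D$ Jordan blocks on $V_x$.

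\begin{defn}[Shape]
The \emph{shape} of the vertex $x$ is the list $\lambda(x)=(\lambda_1(x),\ldots,\lambda_D(x))$ of the sizes of the Jordan blocks of $t$ on $V_x$, in non-increasing order and padded with zeros.
\end{defn}

If $x$ and $y$ are adjacent, then by~\eqref{eq:distance} one of the sets $\W(x),\W(y)$ is obtained from the other by adding a single hyperplane.

\begin{lem}\label{lem:box}
Let $x,y$ be adjacent vertices with $\W(x)\subset\W(y)$. Then $\lambda(y)$ is obtained from $\lambda(x)$ by adding 1 to a single coordinate. Hence $\|\lambda(u)-\lambda(v)\|_1\leq d(u,v)$ for all vertices $u,v$.
\end{lem}

\begin{proof}
Since $V_x\subset V_y$, equation~\eqref{eq:count} shows that, for each $p$, the space $V_y$ has at least as many blocks of size at least $p$ as $V_x$ does. Thus $\lambda_i(x)\leq\lambda_i(y)$ for all $i$. The coordinate sums are $\dim V_x$ and $\dim V_y=\dim V_x+1$.
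\end{proof}

\begin{defn}[Label]
In the situation of Lemma~\ref{lem:box}, suppose that the coordinate that changes passes from $\ell-1$ to $\ell$. The positive integer $\ell$ is the \emph{label} of the edge joining $x$ and $y$.
\end{defn}

\begin{exmp}
In a tree, $\lambda(x)=d(o,x)$, and the label of an edge is the distance from $o$ to its farther endpoint. In a product of $D$ trees, $\lambda(x)$ lists the distances from $o$ to $x$ in the factors, in non-increasing order. Parallel edges need not have the same label. For instance, attach a path of length $L$ to the corner of the standard tiling of $[0,\infty)^2$, and let $o$ be the free end of the path. The vertex $(a,b)$ then has shape $(L+\max(a,b),\min(a,b))$.
\end{exmp}

\begin{rem}
By the theorem of Gansner and Saks~\cite{Gansner,Saks}, the sum $\lambda_1(x)+\ldots+\lambda_i(x)$ is the largest cardinality of a union of $i$ chains in $\W(x)$. We shall not use this description.
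\end{rem}

\section{Lightness of the shape map}\label{sec:light}
The goal of this section is the following theorem, together with its extension to median metric spaces.

\begin{thm}\label{thm:light}
The shape map $\lambda:X^0\to\RR^D$ is $4D^2$-light.
\end{thm}

\subsection{Cores}\label{sec:cores}
Let $B$ be a finite set of positive integers. For $m\geq0$, put
\[b(m)=|B\cap\{1,\ldots,m\}|.\]
We associate to $B$ a subspace of $V_x$ that does not change when $x$ moves along an edge whose label is in $B$.

\begin{defn}[Core]
The \emph{$B$-core} of a finite-dimensional $t$-invariant subspace $U\subseteq V$ is
\[\core_B(U)=\sum_{m\geq0}t^{b(m)}\left(U\cap\ker t^m\right)\subseteq U.\]
\end{defn}

It is clear from the definition that $\core_B(U)\subseteq\core_B(U')$ whenever $U\subseteq U'$.

\begin{lem}\label{lem:codim}
For each vertex $x$, the codimension of $\core_B(V_x)$ in $V_x$ is $\sum_{i=1}^Db(\lambda_i(x))$.
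\end{lem}

\begin{proof}
The core of a direct sum of $t$-invariant subspaces is the direct sum of their cores. It therefore suffices to show that, for a single Jordan block $U$ of size $p$, the core has codimension $b(p)$.

In such a block, $U\cap\ker t^m=t^{\max(p-m,0)}U$. The summand indexed by $m$ is thus $t^{e(m)}U$, where $e(m)=b(m)+\max(p-m,0)$. If $m\geq p$, then $e(m)=b(m)\geq b(p)$. If $m\leq p$, then $e(m)=b(m)+p-m\geq b(p)$, because $B$ has at most $p-m$ elements in $\{m+1,\ldots,p\}$. Finally, $e(p)=b(p)$. Hence $\core_B(U)=t^{b(p)}U$. Since $b(p)\leq p$, this subspace has codimension $b(p)$.
\end{proof}

\subsection{Paths with few labels}
The next proposition is the heart of the paper.

\begin{prop}\label{prop:labels}
Suppose that the vertices $x$ and $y$ are joined by an edge-path all of whose labels belong to the finite set $B$. Then $\core_B(V_x)=\core_B(V_y)$, and $d(x,y)\leq2D|B|$.
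\end{prop}

\begin{proof}
\textbf{The core is constant along the path:} Let $u,v$ be the endpoints of an edge of the path, named so that $\W(u)\subset\W(v)$, and let $\ell\in B$ be its label. In passing from $\lambda(u)$ to $\lambda(v)$, one coordinate changes from $\ell-1$ to $\ell$, and $b(\ell)=b(\ell-1)+1$. By Lemma~\ref{lem:codim}, the codimension of $\core_B(V_v)$ in $V_v$ exceeds that of $\core_B(V_u)$ in $V_u$ by exactly 1. Since $\dim V_v=\dim V_u+1$, the two cores have the same dimension. One is contained in the other, so they are equal.

\textbf{Counting hyperplanes:} It follows that
\[\core_B(V_x)=\core_B(V_y)\subseteq V_x\cap V_y=V_{\W(x)\cap\W(y)}.\]
The codimension of $V_{\W(x)\cap\W(y)}$ in $V_x$ is $|\W(x)-\W(y)|$, so Lemma~\ref{lem:codim} gives
\[|\W(x)-\W(y)|\leq\sum_{i=1}^Db(\lambda_i(x))\leq D|B|.\]
The same holds with $x$ and $y$ exchanged, and~\eqref{eq:distance} completes the proof.
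\end{proof}

\begin{cor}\label{cor:variation}
Suppose that $x$ and $y$ are joined by an edge-path on whose vertices each coordinate $\lambda_i$ takes values in an interval of length at most $\rho$. Then $d(x,y)\leq2D^2\rho$.
\end{cor}

\begin{proof}
Let $m_i$ and $m_i'$ be the least and greatest values of $\lambda_i$ on the path. Every label on the path belongs to $B=\bigcup_{i=1}^D\{m_i+1,\ldots,m_i'\}$, and $|B|\leq D\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:light}]
The map $\lambda$ is 1-Lipschitz by Lemma~\ref{lem:box}. Let $x_0,\ldots,x_m$ be an $r$-chain whose image has diameter at most $r$. Join consecutive terms by geodesics. Each vertex of the resulting edge-path is within distance $r/2$ of some $x_j$. Each $\lambda_i$ therefore takes values on the path in an interval of length at most $2r$, and Corollary~\ref{cor:variation} gives $d(x_0,x_m)\leq4D^2r$.
\end{proof}

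\subsection{Passing to median metric spaces}
The constant in Theorem~\ref{thm:light} depends only on $D$, so the theorem survives subdivision and passage to limits.

\begin{thm}\label{thm:median}
Let $M$ be a median metric space of rank at most $D$. Then there is a $4D^2$-light map $\lambda:M\to\RR^D$.
\end{thm}

\begin{proof}
Fix $o\in M$. Consider the pairs $\alpha=(A,\epsilon)$, where $A\subseteq M$ is a finite median subalgebra containing $o$ and $0<\epsilon\leq1$. They form a directed set, in which $A$ increases and $\epsilon$ decreases.

\textbf{Approximating by cube complexes:} Given $\alpha$, let $Y$ be the weighted cube complex with vertex set $A$ from Section~\ref{sec:medianprelim}. Choose a positive integer $q_\alpha$ such that $Y$ has at most $\epsilon q_\alpha$ hyperplanes. For each hyperplane $H$, cut every edge dual to $H$ into $\lceil q_\alpha w(H)\rceil$ unit edges, and subdivide the cubes accordingly. The result is a CAT(0) cube complex $Y_\alpha$ of dimension at most $D$, whose graph metric $d_\alpha$ satisfies
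\[d(x,y)\leq q_\alpha^{-1}d_\alpha(x,y)\leq d(x,y)+\epsilon\qquad\text{for all }x,y\in A.\]
Define $\lambda^\alpha:M\to\RR^D$ to be $q_\alpha^{-1}$ times the shape map of $(Y_\alpha,o)$ on $A$, and zero outside $A$.

\textbf{Taking a limit:} For every $\alpha$ and $x$, the point $\lambda^\alpha(x)$ lies in $[0,d(o,x)+1]^D$. By Tychonoff's theorem, a subnet of $(\lambda^\alpha)$ converges pointwise to a map $\lambda:M\to\RR^D$. By Lemma~\ref{lem:box}, this map is 1-Lipschitz.

Let $x_0,\ldots,x_m$ be an $r$-chain in $M$ whose image under $\lambda$ has diameter at most $r$, and let $\delta>0$. For $\alpha$ far enough along the subnet, the points $x_j$ lie in $A$ and form a $q_\alpha(r+\delta)$-chain in $Y_\alpha$, and their shapes form a set of diameter at most $q_\alpha(r+\delta)$. Applying Theorem~\ref{thm:light} to $Y_\alpha$ gives
\[d(x_0,x_m)\leq q_\alpha^{-1}d_\alpha(x_0,x_m)\leq4D^2(r+\delta).\]
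Now let $\delta\to0$.
\end{proof}

\section{Dimension and its consequences}\label{sec:dimension}

\subsection{Pulling back covers}
Lipschitz dimension is known to dominate Nagata dimension~\cite{David}. We include the argument in order to record the constant.

\begin{lem}\label{lem:pullback}
Let $f:M\to\RR^n$ be $C$-light, with $n\geq1$. For each $s>0$, the space $M$ is covered by $n+1$ families, each $s$-separated, of sets of diameter at most $2nCs$.
\end{lem}

\begin{proof}
For $0\leq j\leq n$, let $Z_j\subset\RR^n$ consist of the points all of whose coordinates are at distance at least $s$ from $2js+2(n+1)s\ZZ$. A real number is at distance less than $s$ from at most one point of $2s\ZZ$. Each coordinate of a point of $\RR^n$ therefore excludes that point from at most one $Z_j$, so the $n+1$ sets $Z_j$ cover $\RR^n$. Each $Z_j$ is a union of cubes of side $2ns$, any two of which are at distance at least $2s$.

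Declare two points of $f^{-1}(Z_j)$ equivalent if they are joined by an $s$-chain in $f^{-1}(Z_j)$. The equivalence classes form an $s$-separated family. Since $f$ is 1-Lipschitz, any such chain maps into a single cube. It is thus a $2ns$-chain whose image has diameter at most $2ns$, and its endpoints are at distance at most $2nCs$.
\end{proof}

\begin{thm}\label{thm:dimension}
Let $M$ be a median metric space of rank at most $D$. For each $s>0$, the space $M$ is covered by $D+1$ families, each $s$-separated, of sets of diameter at most $8D^3s$. If $X$ is a CAT(0) cube complex of dimension exactly $D$, with the $\ell^1$ metric or the CAT(0) metric, then its Nagata dimension and its Lipschitz dimension are equal to $D$.
\end{thm}

\begin{proof}
The first assertion follows from Theorem~\ref{thm:median} and Lemma~\ref{lem:pullback}. The two metrics on $X$ are bi-Lipschitz equivalent, so we may use the $\ell^1$ metric. The Lipschitz dimension of $X$ is at most $D$ by Theorem~\ref{thm:median}. It is at least the Nagata dimension, by Lemma~\ref{lem:pullback} when it is positive and by the definitions when it is zero. The Nagata dimension is at least the topological dimension, which is at least $D$ because $X$ contains a $D$-cube.
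\end{proof}

\subsection{Applications}
We begin with groups.

\begin{cor}\label{cor:groups}
Let $G$ act properly and cocompactly on $X$. Then $G$, with any word metric, has Nagata dimension at most $D$.
\end{cor}

\begin{proof}
The orbit map is a quasi-isometry, so there is $A\geq1$ with
\[A^{-1}d_G(g,h)-A\leq d(go,ho)\leq Ad_G(g,h)\]
for all $g,h\in G$. For $s\geq1$, pull back the cover given by Theorem~\ref{thm:dimension} at scale $As$. The resulting families are $s$-separated, and their members have diameter at most $A^2(8D^3+1)s$. For $s<1$, use the cover by singletons.
\end{proof}

\begin{cor}\label{cor:lipschitz}
Let $(M,d)$ be a median metric space of rank at most $D$.
\begin{enumerate}
\item For all sufficiently small $p>0$, the space $(M,d^p)$ admits a bi-Lipschitz embedding in a product of $D+1$ metric trees.
\item Let $Y$ be a Banach space or a complete CAT(0) space. There is a constant $C$ such that every $L$-Lipschitz map from a subset of $M$ to $Y$ extends to a $CL$-Lipschitz map $M\to Y$.
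\item $M$ has Markov type 2.
\end{enumerate}
\end{cor}

\begin{proof}
Lang and Schlichenmaier prove $(1)$ and $(2)$ for every metric space of Nagata dimension at most $D$~\cite{LS}, so these follow from Theorem~\ref{thm:dimension}.

For $(3)$ we use the following theorem of Ding, Lee and Peres~\cite{DLP}. Suppose there is a constant $K$ such that, for each $\tau>0$, some 1-Lipschitz map $f$ from $M$ to a Hilbert space satisfies $\|f(x)-f(y)\|\geq\tau/K$ whenever $d(x,y)\geq\tau$. Then $M$ has Markov type 2.

Let $\mathcal U$ be the cover from Theorem~\ref{thm:dimension} at scale $s=\tau/(8D^3+1)$. Define $g:M\to\ell^2(\mathcal U)$ by $g(x)_U=\max(0,\frac s2-d(x,U))$. Each $g(x)$ has at most one nonzero coordinate in each of the $D+1$ families, so $g$ is $\sqrt{2D+2}$-Lipschitz. If $d(x,y)\geq\tau$ and $x\in U\in\mathcal U$, then $d(y,U)\geq s$, whence $\|g(x)-g(y)\|\geq s/2$. Take $f=g/\sqrt{2D+2}$.
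\end{proof}

Hume showed that finite Nagata dimension bounds the separation profile of a graph of bounded degree~\cite{Hume}. In our setting the labels give the cuts directly.

\begin{cor}\label{cor:separation}
Suppose that every vertex of $X$ has degree at most $\Delta$. There is a constant $C=C(D,\Delta)$ such that any subgraph of the 1-skeleton with $N\geq2$ vertices can be cut into components with at most $N/2$ vertices each, by deleting at most $CN/\log N$ edges.
\end{cor}

\begin{proof}
Let $L$ be the largest integer with $(\Delta+1)^{2D^2L}\leq N/2$. If $L=0$, then $N$ is bounded in terms of $D$ and $\Delta$, and we delete every edge. Otherwise, some residue class modulo $L$ contains the labels of at most $\Delta N/(2L)$ edges of the subgraph. Delete those edges. On any path in what remains, each $\lambda_i$ is confined to a set of $L$ consecutive integers. By Corollary~\ref{cor:variation}, each component lies in a ball of radius $2D^2L$ in $X^0$, and such a ball has at most $(\Delta+1)^{2D^2L}\leq N/2$ vertices. Since $L$ is comparable to $\log N$, the claim follows.
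\end{proof}

The order $N/\log N$ is attained by the product of two trivalent trees~\cite{BST}.

\section{Buildings and the simplicial boundary}\label{sec:buildings}
Let $\OO=\Bbbk[[t]]$ and $\FF=\Bbbk((t))$, and put $n=2D$. Every vector of $V$ is killed by a power of $t$, so $V$ is an $\OO$-module, and its submodules are its $t$-invariant subspaces. Dimensions are taken over $\Bbbk$ unless we indicate otherwise.

\subsection{An isometric embedding}
A \emph{lattice} is a finitely generated $\OO$-submodule of $\FF^n$ that spans $\FF^n$ over $\FF$. Let $\mathcal B$ be the graph whose vertices are the lattices, two being adjacent when one has codimension 1 in the other. Its graph metric is
\begin{equation}\label{eq:lattices}
d_{\mathcal B}(\Lambda,\Lambda')=\dim\frac{\Lambda}{\Lambda\cap\Lambda'}+\dim\frac{\Lambda'}{\Lambda\cap\Lambda'}.
\end{equation}
Indeed, composition series for the two quotients give a path of this length, and the right-hand side changes by exactly 1 when $\Lambda'$ is replaced by a neighbour.

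The lattices are the vertices of the (extended) Bruhat--Tits building of $\GL_n(\FF)$, which is the product of a line and a Euclidean building of type $\widetilde A_{n-1}$. Any two of them lie in a common apartment. The vertex set of an apartment is a copy of $\ZZ^n$, on which~\eqref{eq:lattices} is the $\ell^1$ metric.

Define a $\Bbbk$-linear map $\Phi:V\to(\FF/\OO)^n$ by letting the $j^{th}$ coordinate of $\Phi(v)$ be the class of the finite sum
\[\sum_{m\geq0}\phi_j(t^mv)\,t^{-m-1}.\]

\begin{lem}\label{lem:injective}
The map $\Phi$ is a homomorphism of $\OO$-modules. It is injective on $V_I$ for every down-set $I$ of width at most $2D$.
\end{lem}

\begin{proof}
Multiplying the displayed sum by $t$ gives $\phi_j(v)+\sum_{m\geq0}\phi_j(t^{m+1}v)\,t^{-m-1}$, and $\phi_j(v)\in\OO$. Hence $t\Phi(v)=\Phi(tv)$, which proves the first assertion.

Suppose that $V_I\cap\ker\Phi\neq0$. This is a submodule, so it contains a nonzero vector $v$ with $tv=0$. The $j^{th}$ coordinate of $\Phi(v)$ is then the class of $\phi_j(v)t^{-1}$. Thus $\phi_j(v)=0$ for all $j\leq2D$, contradicting Lemma~\ref{lem:blocks}.
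\end{proof}

For $x\in X^0$, let $\Lambda_x\subset\FF^n$ be the preimage of $\Phi(V_x)$ under the quotient map $\FF^n\to(\FF/\OO)^n$. It is an $\OO$-submodule containing $\OO^n$ with finite codimension, and is therefore a lattice.

\begin{thm}\label{thm:building}
The map $x\mapsto\Lambda_x$ is an isometric embedding of the 1-skeleton of $X$ in $\mathcal B$.
\end{thm}

\begin{proof}
Let $x,y$ be vertices. The down-set $\W(x)\cup\W(y)$ has width at most $2D$, so $\Phi$ is injective on $V_x+V_y$ by Lemma~\ref{lem:injective}. Hence $\Phi(V_x)\cap\Phi(V_y)=\Phi(V_x\cap V_y)$, and
\[\dim\frac{\Lambda_x}{\Lambda_x\cap\Lambda_y}=\dim\frac{V_x}{V_x\cap V_y}=|\W(x)-\W(y)|.\]
The same holds with $x$ and $y$ exchanged. Comparing~\eqref{eq:distance} with~\eqref{eq:lattices} gives $d_{\mathcal B}(\Lambda_x,\Lambda_y)=d(x,y)$.
\end{proof}

Since $\Lambda_x/\Lambda_o\cong V_x$, the shape $\lambda(x)$ records the relative position of the lattices $\Lambda_o$ and $\Lambda_x$.

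\subsection{Simplices at infinity}
We recall the definitions from~\cite[Section~3]{Hagen}. A \emph{unidirectional boundary set} is an infinite set $\mathcal U$ of hyperplanes with three properties. It contains every hyperplane separating two of its members. Among any three pairwise non-crossing members, one separates the other two. Each member has a halfspace containing only finitely many members.

The simplices of $\simp X$ are the classes of such sets modulo finite symmetric difference, and $u$ is a face of $v$, written $u\leq v$, if some representative of $u$ is contained in some representative of $v$. The set $\W(\gamma)$ of hyperplanes crossing a combinatorial geodesic ray $\gamma$ is a unidirectional boundary set. The simplices arising in this way are \emph{visible}, and $X$ is \emph{fully visible} if there are no others.

Every visible simplex is represented by a ray starting at $o$. Indeed, for any geodesic ray $\gamma$, the integers $d(o,\gamma(m))-m$ are non-increasing and bounded below, so they are eventually constant. A geodesic from $o$ to a distant vertex of $\gamma$, followed by the rest of $\gamma$, is then a geodesic ray.

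The spherical building at infinity of $\GL_n(\FF)$ is the order complex of the poset of proper nonzero $\FF$-subspaces of $\FF^n$.

\begin{thm}\label{thm:boundary}
To each visible simplex $v$ of $\simp X$ one can assign an $\FF$-subspace $S(v)\subset\FF^n$, with $1\leq\dim_{\FF}S(v)\leq D$, so that:
\begin{enumerate}
\item $u\leq v$ if and only if $S(u)\subseteq S(v)$;
\item if the geodesic ray $\gamma$ starts at $o$ and represents $v$, then exactly $\dim_{\FF}S(v)$ coordinates of $\lambda$ are unbounded on $\gamma$.
\end{enumerate}
In particular, if $X$ is fully visible, then the barycentric subdivision of $\simp X$ is isomorphic to a full subcomplex of the spherical building of $\GL_n(\FF)$.
\end{thm}

\begin{proof}
Let $\gamma$ be a geodesic ray starting at $o$. Then $\W(\gamma)$ is the increasing union of the sets $\W(\gamma(j))$, so it is an infinite down-set of width at most $D$. Write $V_\gamma=V_{\W(\gamma)}$.

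\textbf{The divisible part:} Call a submodule $U$ \emph{divisible} if $tU=U$. By Lemma~\ref{lem:injective}, $V_\gamma$ embeds in $(\FF/\OO)^n$, and so is an artinian $\OO$-module. The descending chain $(t^mV_\gamma)_{m\geq0}$ therefore stabilises, at a divisible submodule $V_\gamma^\infty$. Each quotient $t^mV_\gamma/t^{m+1}V_\gamma$ is an artinian vector space, so $V_\gamma^\infty$ has finite codimension in $V_\gamma$. In particular, $V_\gamma^\infty\neq0$. Any submodule of finite codimension in $V_\gamma$ contains $V_\gamma^\infty$, since $t$ is nilpotent on the quotient.

\textbf{Comparing two rays:} Let $\gamma,\gamma'$ start at $o$ and represent $u,v$ respectively. We claim that the following are equivalent:
\begin{enumerate}
\item[(a)] $u\leq v$;
\item[(b)] $\W(\gamma)-\W(\gamma')$ is finite;
\item[(c)] $V_\gamma^\infty\subseteq V_{\gamma'}^\infty$.
\end{enumerate}
Clearly (a) implies (b). If (b) holds, then $\W(\gamma)\cap\W(\gamma')$ is a unidirectional boundary set that represents $u$ and is contained in $\W(\gamma')$, so (a) holds. Next, (b) says that $V_\gamma\cap V_{\gamma'}$ has finite codimension in $V_\gamma$. By the previous step, this is equivalent to $V_\gamma^\infty\subseteq V_{\gamma'}$. Since $V_\gamma^\infty$ is divisible, that inclusion is equivalent to (c).

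\textbf{The subspaces:} The ring $\OO$ is a complete discrete valuation ring. By Matlis duality~\cite{Matlis}, sending a subspace of $\FF^n$ to its image in $(\FF/\OO)^n$ is an isomorphism from the poset of $\FF$-subspaces to the poset of divisible submodules. The image of $S$ is isomorphic to $(\FF/\OO)^{\dim_{\FF}S}$, so the kernel of $t$ on it has dimension $\dim_{\FF}S$.

If $\gamma$ represents $v$, let $S(v)$ be the subspace whose image is $\Phi(V_\gamma^\infty)$. By the previous step, this does not depend on the choice of $\gamma$. We have
\[\dim_{\FF}S(v)=\dim\left(V_\gamma^\infty\cap\ker t\right),\]
which is positive, and is at most $D$ by Lemma~\ref{lem:blocks}. For two rays, $\Phi$ is injective on $V_\gamma+V_{\gamma'}$ by Lemma~\ref{lem:injective}. Condition (c) is therefore equivalent to $S(u)\subseteq S(v)$. This proves $(1)$, and the last assertion of the theorem follows from it.

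\textbf{Unbounded coordinates:} Let $p$ be so large that $t^{p-1}V_\gamma=V_\gamma^\infty$. The finite-dimensional space $V_\gamma^\infty\cap\ker t$ is the increasing union of the spaces $t^{p-1}V_{\gamma(j)}\cap\ker t$. By~\eqref{eq:count}, for all large $j$, exactly $\dim_{\FF}S(v)$ coordinates of $\lambda(\gamma(j))$ are at least $p$. This holds for every large $p$, which proves $(2)$.
\end{proof}

\begin{rem}
Suppose that $X$ is fully visible and that the simplex $v$ has $m$ vertices. A maximal chain of faces of $v$ gives a flag of $m$ nonzero subspaces of $S(v)$, so $m\leq\dim_{\FF}S(v)\leq D$. Along a ray representing $v$, there are thus at least as many unbounded Jordan blocks as there are minimal pieces in Hagen's decomposition. There can be more. In the band formed by the squares of the standard tiling of $[0,\infty)^2$ that meet the diagonal, the hyperplanes form a single minimal piece, while both coordinates of the shape are unbounded.
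\end{rem}

Our construction depends on a base vertex and uses an infinite residue field. Also, Corollary~\ref{cor:lipschitz} embeds only a snowflake of $X$ in a product of trees. The following questions are therefore not settled here.

\begin{question}
If $X$ has bounded degree, can the field in Theorem~\ref{thm:building} be taken to be finite? Does every finite-dimensional CAT(0) cube complex embed quasi-isometrically in a finite product of trees?
\end{question}

\end{document}
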